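\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, mathrsfs, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bo}{\mathbf{0}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bbe}{\boldsymbol{\beta}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
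\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}

\title[Khintchine--Groshev theorem on lines and fractals]{Inhomogeneous Khintchine--Groshev theorem without monotonicity on lines and fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kim proved that the inhomogeneous Khintchine--Groshev theorem for one linear form in two variables needs no monotonicity assumption. We show that its conclusion holds on every line of a given direction in the plane, apart from a set of lines of Hausdorff dimension at most $2/3$. It also holds for every measure of Fourier $\ell^1$ dimension greater than $3/2$. Neither constant can be lowered. We find the optimal constants for all systems of $m\geq1$ forms in $n\geq2$ variables, and we allow moving targets.
\end{abstract}

\maketitle

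\section{Introduction}
For a monotonic function $\psi$, Khintchine's theorem \cite{Khi} says that $\|qx\|<\psi(q)$ has infinitely many solutions $q\in\N$ for almost no or almost every $x$, according as $\sum\psi(q)$ converges or diverges. Groshev \cite{Gro} treated systems of linear forms, and inhomogeneous versions are due to Sz\"usz \cite{Szu}, Schmidt \cite{Sch} and Sprind\v zuk \cite{Spr}. These theorems have been strengthened by removing monotonicity, and also by replacing Lebesgue measure with a singular measure. In this paper we do both at once.

\subsection{The dichotomy on subspaces and fractals}
We regard $\bx\in\R^{nm}$ as an $n\times m$ matrix and $\bq\in\Z^n$ as a row vector. We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to the nearest integer vector. Let $\psi:\N\to\R_{\geq0}$, and let $\by=(\by_\bq)$ be any family of points of $\R^m$, the \emph{moving targets}. A constant family is an \emph{inhomogeneous parameter}. Put
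$$\sA^\by_{n,m}(\psi)=\{\bx\in\R^{nm}:\|\bq\bx-\by_\bq\|<\psi(|\bq|)\text{ for infinitely many }\bq\in\Z^n\setminus\{\bo\}\}$$
and $S(\psi)=\sum_{h\geq1}h^{n-1}\psi(h)^m$. A Borel measure on $\R^{nm}$ \emph{satisfies the dichotomy} for $(\psi,\by)$ if $\sA^\by_{n,m}(\psi)$ is null when $S(\psi)<\infty$, and has null complement when $S(\psi)=\infty$.

\begin{theorem*}[Inhomogeneous Khintchine--Groshev without monotonicity]
If $nm\geq2$, then Lebesgue measure satisfies the dichotomy for every $\psi$ and every inhomogeneous parameter.
\end{theorem*}

The homogeneous case was completed by Beresnevich and Velani \cite{BV}, and the case $nm\geq3$ by Allen and Ram\'irez \cite{AR}. The case $(n,m)=(2,1)$ is the main theorem of Kim \cite{Kim}, after Hauke \cite{Hau} had treated non-Liouville irrational parameters. Allen, Hauke-Treuer and Ram\'irez \cite{AHR} settled the case $(1,2)$. The statement is false for $nm=1$ \cite{DS}.

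Our first result concerns families of parallel affine subspaces. Let $1\leq l\leq n-1$. For an $(n-l)\times l$ matrix $\bal$ and an $(n-l)\times m$ matrix $\bbe$, let
$$L_{\bal,\bbe}=\left\{\begin{pmatrix}\bz\\ \bal\bz+\bbe\end{pmatrix}:\bz\in\R^{l\times m}\right\}\subset\R^{nm}.$$
When $m=1$, every $l$-dimensional affine subspace has this form after a permutation of the coordinates. Let $\sE_{\bal}(\psi,\by)$ be the set of $\bbe$ for which Lebesgue measure on $L_{\bal,\bbe}$ does not satisfy the dichotomy for $(\psi,\by)$. By Fubini's theorem, the theorem above says precisely that this set is null.

\begin{theorem}\label{thm1}
Let $n\geq2$, $m\geq1$ and $1\leq l\leq n-1$. For every $\bal$, every $\psi:\N\to\R_{\geq0}$ and all moving targets $\by$,
$$\dim_{\rm H}\sE_{\bal}(\psi,\by)\leq m(n-l)-\frac{ml}{m+n}.$$
In particular, for $(n,m)=(2,1)$ and any slope $\alpha$, the dichotomy holds on the line $x_2=\alpha x_1+\beta$ for all $\beta$ outside a set of Hausdorff dimension at most $2/3$.
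\end{theorem}

For monotonic $\psi$ and $m=1$, Beresnevich, Ganguly, Ghosh and Velani \cite{BGGV} proved the inhomogeneous dichotomy on affine subspaces that satisfy a Diophantine condition. For the lines $x_2=\beta$, their condition excludes a set of $\beta$ of dimension $2/3$. Without monotonicity, no such set can serve for all $\psi$. Indeed, almost every $\beta$ admits $q_1<q_2<\cdots$ with $q_j\|q_j\beta\|<j^{-2}$. If $\psi(q_j)=j^{-2}q_j^{-1}$ and $\psi=0$ elsewhere, then $S(\psi)<\infty$, yet the whole line $x_2=\beta$ lies in $\sA^0_{2,1}(\psi)$. Theorem \ref{thm1} says that the exceptional set, which now depends on $\psi$, still has dimension at most $2/3$.

Our second result concerns general measures. Following Yu \cite{Yu}, the \emph{Fourier $\ell^1$ dimension} of a probability measure $\mu$ on $[0,1]^D$ is
$$\dim_{\ell^1}\mu=\sup\Big\{s:\sum_{\xi\in\Z^D,\,|\xi|\leq R}|\widehat\mu(\xi)|\ll R^{D-s}\text{ for }R\geq1\Big\}.$$

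\begin{theorem}\label{thm2}
Let $n\geq2$ and $m\geq1$, and let $\mu$ be a Borel probability measure on $[0,1]^{nm}$ with
$$\dim_{\ell^1}\mu>nm-\frac{m(n-1)}{m+n-1}.$$
Then $\mu$ satisfies the dichotomy for every $\psi:\N\to\R_{\geq0}$ and all moving targets $\by$. For $(n,m)=(2,1)$ the condition is $\dim_{\ell^1}\mu>3/2$.
\end{theorem}

For example, the natural measure on the numbers that omit the digit $b-1$ in base $b$ has Fourier $\ell^1$ dimension at least $\log\big((b-1)/(4+\log 2b)\big)/\log b$ by \cite[\S2]{CVY}. Theorem \ref{thm2} therefore applies to its $nm$-fold product when $b$ is large, and $b\geq10^5$ suffices for $(n,m)=(2,1)$.

Khintchine-type theorems on fractals for monotonic $\psi$ were proved by Khalil and Luethi \cite{KL}, Datta and Jana \cite{DJ}, and B\'enard, He and Zhang \cite{BHZ}. The result closest to Theorem \ref{thm2} is due to Chow and Yu \cite{CY}. It gives the inhomogeneous dichotomy for $n=1$ and monotonic $\psi$ when $\dim_{\ell^1}\mu>m-\frac{m-1}{m+1}$.

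The constants in both theorems are optimal.

\begin{theorem}\label{thm3}
Let $n\geq2$, $m\geq1$ and $1\leq l\leq n-1$.
\begin{enumerate}
\item[(a)] For $\bal=\bo$, equality holds in Theorem \ref{thm1} for some $\psi$ with $S(\psi)<\infty$ and $\by=\bo$. It also holds for some $\psi$ with $S(\psi)=\infty$ and almost every inhomogeneous parameter $\by$.
\item[(b)] There are a probability measure $\mu$ with $\dim_{\ell^1}\mu=nm-\frac{m(n-1)}{m+n-1}$ and a function $\psi$ with $S(\psi)<\infty$ such that $\mu(\sA^{\bo}_{n,m}(\psi))=1$.
\end{enumerate}
\end{theorem}

\subsection{Strategy of proofs}
The set $\sA^\by_{n,m}(\psi)$ is the limsup of the sets
$$A_\bq=\{\bx\in\R^{nm}:\|\bq\bx-\by_\bq\|<\psi(|\bq|)\}.$$
For Lebesgue measure, $A_\bq$ and $A_{\bq'}$ are independent unless $\bq\parallel\bq'$, so only parallel pairs matter in \cite{BV, Hau, Kim}. For a singular measure, both kinds of pairs need an argument.

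For parallel pairs we follow the idea, going back to Gallagher \cite{Gal}, of deleting parts of $A_\bq$. In \cite{BV, Kim, AHR} the deletion is given by a coprimality condition. Here we delete greedily, and we bound the loss by counting four-cycles in the manner of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}. The remaining parallel sets have bounded overlap at every point (Lemma \ref{select}), so this step works for every measure.

For non-parallel pairs we compare the first two moments of a smooth counting function with their Lebesgue values. This is the moment transference method of Chow and Yu \cite{CY}, and the first moment is treated as in \cite{Yu, CVY}. The main task is to obtain a power saving in the second moment when $\psi$ is supported on an arbitrary set of heights. Lemma \ref{reps} bounds the multiplicity of each frequency, and this suffices for Theorem \ref{thm2}. For Theorem \ref{thm1} we average Lebesgue measure on $L_{\bal,\bbe}$ against a Frostman measure on the exceptional set. The Fourier transform of the resulting measure is supported near a linear subspace, and Lemma \ref{strip} counts the frequencies that lie there. Theorem \ref{thm3} uses a version of Kaufman's construction of measures on well approximable numbers \cite{Kau}.

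\subsection*{Remarks}
Each of Theorems \ref{thm1} and \ref{thm2} contains \cite[Theorem 1]{Kim}, together with its moving target version, which is the case $(2,1)$ of \cite[Conjecture 2]{AR}.

Three questions are not settled here. The bound in Theorem \ref{thm1} may be improvable for particular directions $\bal$. We do not know whether it extends to the translates of a curve. Finally, the threshold in Theorem \ref{thm2} is forced by the convergence part. For the divergence part alone, with $(n,m)=(2,1)$, we only know that the threshold lies between $4/3$ and $3/2$; see the end of Section \ref{sec5}.

\section{Preliminaries}
Throughout, $n\geq2$ and
$$\gamma_1=\frac{ml}{m+n},\qquad\gamma_2=\frac{m(n-1)}{m+n-1}.$$
We write $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x)$, identifying matrices with vectors. The matrix $(a_ik_j)_{i,j}$ is denoted by $\ba\otimes\bk$, so that $(\bq\otimes\bk)\cdot\bx=\bk\cdot(\bq\bx)$. We use the divisor bound $\tau(h)\ll_\delta h^\delta$ and the following elementary fact:
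\begin{equation}\label{factor}
\text{an integer matrix }\Xi\neq\bo\text{ has at most }2\tau(\gcd\Xi)\text{ integer factorizations }\ba\otimes\bk.
\end{equation}

Fix a smooth $w:\R^m\to[0,1]$ with compact support in $(-1,1)^m$ and $\int w=1$. In each dimension $D$, fix a Schwartz function $W\geq0$ that is positive almost everywhere, is at least $1$ on $[-1,1]^D$, and has $\widehat W(\xi)=0$ for $|\xi|\geq1$. A product of squares of suitable band-limited functions of one variable has these properties.

\subsection{Blocks}
Let $0<\varepsilon<1/(10m)$, and let $h_0$ be large in terms of $n,m,\varepsilon$. The letters $H,H'$ denote numbers in $\{1,2,4,\dots\}$.

\begin{definition}
A function $\psi$ is \emph{normalized} if it vanishes below $h_0$, every nonzero value $\psi(h)$ is an integer power of $2$ with $\psi(h)\geq h^{-n/m-\varepsilon}$, and
$$\sum_{H\leq h<2H}h^{n-1}\psi(h)^m\leq1\quad\text{for every }H.$$
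If $\cH=\{h\in[H,2H):\psi(h)=1/T\}$ is nonempty, we call $\cB=\{\bq\in\Z^n:|\bq|\in\cH\}$ a \emph{block} with parameters $(H,T)$.
\end{definition}

To prove that a measure satisfies the dichotomy for all $\psi$, it is enough to consider normalized $\psi$. If $S(\psi)<\infty$, round $\max\{\psi(h),h^{-n/m-\varepsilon}\}$ up to a power of $2$ and replace finitely many values by $0$. The series still converges, and the limsup set does not shrink. If $S(\psi)=\infty$, scale $\psi$ down on each range $[H,2H)$ that contributes more than $1$, so that it contributes $1$. Then round down to powers of $2$, and discard the values with $h<h_0$ or $\psi(h)<h^{-n/m-\varepsilon}$. The series still diverges, and the limsup set does not grow.

Implied constants may depend on $n,m,\varepsilon,\bal$ and the measure under consideration, but not on the blocks. We write $X\lesssim Y$ if $X\ll H^{c\varepsilon}Y$, where $c$ depends only on $n$ and $m$. When two blocks are involved, $H$ is the larger height parameter. Every block satisfies
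\begin{equation}\label{block}
\#\cB\ll H^{n-1}\#\cH\leq T^m,\qquad H^{(n-1)/m}\leq T\leq(2H)^{n/m+\varepsilon}.
\end{equation}
Hence there are $O(\log2H)$ blocks with a given $H$, and
\begin{equation}\label{TH}
TH\lesssim H^{1+n/m},\qquad(TH)^{\gamma_2}\leq T^m.
\end{equation}

\begin{definition}\label{defQ}
A set $\cC\subset\{\bq\in\Z^n:q_n=|\bq|>0\}$ is \emph{admissible} if it contains at least $h^{n-1}$ vectors of norm $h$ for every $h\in\N$. Given such a set and a normalized $\psi$, let
$$\cQ=\{\bq\in\cC:\psi(|\bq|)>0,\ \gcd(\bq)\leq|\bq|^\varepsilon\}.$$
For $\bq\in\cQ$ we always write $\bq=d\bu$ with $d=\gcd(\bq)$, and likewise $\bq'=d'\bu'$. Thus $\bu$ is primitive, $|\bu|\geq|\bq|^{1-\varepsilon}$, and $\bq\parallel\bq'$ if and only if $\bu=\bu'$.

Let $\cB,\cB'$ be blocks with parameters $(H,T),(H',T')$, where $H'\leq H$. We denote by $\cT$ the set of $(\bq,\bq',\bk,\bk')$ with $\bk,\bk'\in\Z^m$ and
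$$\bq\in\cQ\cap\cB,\quad\bq'\in\cQ\cap\cB',\quad\bq\nparallel\bq',\quad0<|\bk|\leq H^{2\varepsilon}T,\quad0<|\bk'|\leq H^{2\varepsilon}T'.$$
The \emph{frequency} of such a quadruple is $\bu\otimes\bk+\bu'\otimes\bk'$.
\end{definition}

\subsection{Parallel vectors}
Let $y_\bq$ be the first coordinate of $\by_\bq$. For $\bq\in\cQ$ and $a\in\Z/d\Z$, let $I(\bq,a)\subset\R/\Z$ be the open interval with center $(a+y_\bq)/d$ and radius $\psi(|\bq|)/d$.

\begin{lemma}\label{select}
Let $\psi$ be normalized and finitely supported, and let $\cC$ be admissible. There are a constant $C_0=C_0(n)$ and sets $P_\bq\subset\Z/d\Z$, for $\bq\in\cQ$, such that
\begin{enumerate}
\item[(i)] $\sum_{\bq\in\cQ}\frac{\#P_\bq}{d}\psi(|\bq|)^m\geq\frac12S(\psi)$;
\item[(ii)] for each primitive $\bu$, no point lies in more than $C_0$ of the intervals $I(\bq,a)$ with $\bq=d\bu\in\cQ$ and $a\in P_\bq$.
\end{enumerate}
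\end{lemma}
\begin{proof}
A vector with $q_n=|\bq|=h$ can be divisible by $s$ only if $s\mid h$, and then
\begin{equation}\label{divisible}
\#\{\bq:q_n=|\bq|=h,\ s\mid\bq\}\leq(3h/s)^{n-1}\leq3^{n-1}h^{n-1}/s.
\end{equation}
So the gcd condition in Definition \ref{defQ} excludes at most $3^{n-1}\tau(h)h^{n-1-\varepsilon}$ vectors of norm $h$. Since $h_0$ is large,
\begin{equation}\label{mass}
\sum_{\bq\in\cQ}\psi(|\bq|)^m\geq\tfrac34S(\psi).
\end{equation}

\textit{Step 1. The deletion rule:} Let $Z_0\geq2$ be a power of $2$, to be chosen. Two parallel vectors of $\cQ$ can be written uniquely as $\bq=s\bg$ and $\bq'=t\bg$, with $\bg\in\Z^n$ and coprime $s,t\in\N$. Delete $a\in\Z/d\Z$ if $I(\bq,a)$ meets some $I(\bq',a')$, deleted or not, with
$$\bq'\parallel\bq,\qquad\max\{s,t\}\geq Z_0,\qquad\psi(|\bq'|)^m/t\geq\psi(|\bq|)^m/s.$$
Let $P_\bq$ consist of the remaining residues. Intervals with the same $\bq$ are disjoint. If remaining intervals of two parallel vectors meet, then the ratio $t/s$ of the vectors has $s,t<Z_0$. Hence (ii) holds with $C_0=Z_0^2$.

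\textit{Step 2. A graph with few four-cycles:} Fix $\bg=g\bu$, with $g\in\N$ and $\bu$ primitive, and fix a power of two $Z\geq Z_0$. We consider only those $s\in\N$ with $s\bg\in\cQ$, and put $v_s=\psi(s|\bg|)^m/s$. Multiplication by $g$ maps $I(s\bg,a)$ onto the interval $J(s,a)$ with center $(a+y_{s\bg})/s$ and radius $\psi(s|\bg|)/s$. This interval depends only on $a\bmod s$. Let $N(s)$ be the number of $a\bmod s$ such that $J(s,a)$ meets some $J(t,b)$ with
$$\gcd(s,t)=1,\qquad Z\leq\max\{s,t\}<2Z,\qquad v_t\geq v_s.$$
The sum in (i) falls short of the sum in \eqref{mass} by at most
\begin{equation}\label{loss}
\sum_\bg\sum_Z\sum_sN(s)v_s.
\end{equation}
For each $(s,a)$ counted by $N(s)$, choose one such $t$ and draw an arrow $s\to t$ with label $a$.

Put $\Delta=|\bu|^{2\varepsilon}$. Since $h_0\leq|s\bg|\leq|\bu|^2$, we have $s\leq\Delta$ and $\Delta>8$. Moreover $\psi(s|\bg|)\leq|\bu|^{-1/m}\leq\Delta^{-5}$. So the centers of two intersecting intervals $J$ are at distance less than $\Delta^{-4}/4$.

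Suppose that two arrows $s\to t$ have labels $a$ and $a'$. Subtracting the two differences of centers, we find that a number in $\frac{a-a'}{s}+\frac1t\Z$ is at distance less than $\Delta^{-4}$ from an integer. Its denominator is at most $\Delta^2$, so it is an integer, and $a\equiv a'\pmod s$. Thus there are no repeated arrows.

Now suppose that $s\to t$ and $s\to t'$ have labels $a$ and $a'$, and that $s'\to t$ and $s'\to t'$ are also arrows. In the alternating sum of the four differences of centers, all the targets cancel. Hence a number in
$$\frac{a-a'}{s}+\frac1{s'}\Z+\frac1t\Z+\frac1{t'}\Z$$
is at distance less than $\Delta^{-4}\leq(ss'tt')^{-1}$ from an integer, and so is an integer. Multiplying by $s'tt'$ and using $\gcd(s,tt')=1$, we get $s\mid(a-a')s'$. Distinct arrows from $s$ have distinct labels. Therefore
\begin{equation}\label{codegree}
\#\{t:s\to t\text{ and }s'\to t\}\leq\gcd(s,s'),
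\end{equation}
and this includes the case $s=s'$.

\textit{Step 3. Counting arrows:} The sum $\sum_sN(s)v_s$ is the sum of $v_s$ over all arrows $s\to t$. An arrow with $\min\{s,t\}<Z^{7/8}$ has an endpoint $z\in[Z,2Z)$, and $v_s\leq v_z$. These arrows contribute at most $2Z^{7/8}\sum_{Z\leq z<2Z}v_z$.

For the other arrows, let $\lambda>0$ and $V=\{s\in[Z^{7/8},2Z):v_s>\lambda\}$. Let $E$ be the number of these arrows that start in $V$. They all end in $V$, because $v_t\geq v_s$. Applying the Cauchy--Schwarz inequality to the in-degrees, and then \eqref{codegree}, we obtain
$$E^2\leq\#V\sum_{s,s'\in V}\gcd(s,s')\leq\#V\sum_{s\in V}2Z\tau(s)\ll(\#V)^2Z^{3/2}.$$
So $E\ll Z^{3/4}\#V$. Integration over $\lambda$ shows that these arrows contribute $O\big(Z^{3/4}\sum_{s\geq Z^{7/8}}v_s\big)$. A given $s$ occurs in this bound only when $Z^{3/4}\leq s^{6/7}$. Summing both contributions over $Z$ gives
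$$\sum_Z\sum_sN(s)v_s\ll\sum_{s\geq Z_0^{7/8}}s^{7/8}v_s=\sum_{s\geq Z_0^{7/8}}s^{-1/8}\psi(s|\bg|)^m,$$
with an absolute constant. By \eqref{divisible}, the sum \eqref{loss} is $O_n\big(S(\psi)\sum_{s\geq Z_0^{7/8}}s^{-9/8}\big)$. This is at most $S(\psi)/4$ if $Z_0$ is large in terms of $n$, and (i) follows from \eqref{mass}.
\end{proof}

\subsection{Non-parallel vectors}
\begin{lemma}\label{reps}
Let $\Xi\in\Z^{nm}$ and $K\geq1$. The number of quadruples in $\cT$ with frequency $\Xi$ is $\lesssim T^m$. The number of those that also have $|\bk|\geq K$ is $\lesssim T'^m(1+T'/K)$.
\end{lemma}
\begin{proof}
By \eqref{block}, there are $O(T^m)$ choices of $\bq$. Fix one. Taking the exterior product of $\bu$ with each column of $\Xi$ gives
$$\bu\wedge\Xi=(\bu\wedge\bu')\otimes\bk'\neq\bo.$$
The entries of this matrix are bounded by a fixed power of $2H$. By \eqref{factor}, there are $\lesssim1$ choices of $\bu\wedge\bu'$ and $\bk'$. Since $\bu$ is primitive, $\bu\wedge\bu'$ determines $\bu'$ modulo $\Z\bu$. As $|\bu|\geq H^{1-\varepsilon}$ and $|\bu'|<2H$, this leaves $\lesssim1$ choices of $\bu'$. There are $\lesssim1$ choices of $d'$, and $\bk$ is then determined.

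For the second bound, fix $\bq'$ instead, in $O(T'^m)$ ways. As before, there are $\lesssim1$ choices of $\bu'\wedge\bu$, $\bk$ and $d$. If $(\bu_0,\bk'_0)$ is one solution with these data, then every solution has the form
$$\bu=\bu_0+j\bu',\qquad\bk'=\bk'_0-j\bk\qquad(j\in\Z).$$
Since $|\bk|\geq K$ and $|\bk'|\lesssim T'$, there are $\lesssim1+T'/K$ values of $j$.
\end{proof}

\subsection{Fourier estimates give the dichotomy}
\begin{lemma}\label{criterion}
Let $\mu$ be a Borel probability measure on $\R^{nm}$, let $\psi$ be normalized, let $\by$ be arbitrary, and let $\eta>0$.

\textup{(a)} If $S(\psi)<\infty$ and every block satisfies
\begin{equation}\label{C}
T^{-m}\sum_{\bq\in\cB}\ \sum_{0<|\bk|\leq T}|\widehat\mu(\bq\otimes\bk)|\ll H^{-\eta},
\end{equation}
then $\mu(\sA^\by_{n,m}(\psi))=0$.

\textup{(b)} Suppose that $S(\psi)=\infty$ and that, for some admissible $\cC$,
\begin{align}
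T^{-m}\sum_{\bq\in\cQ\cap\cB}\ \sum_{0<|\bk|\leq H^{2\varepsilon}T}|\widehat\mu(\bu\otimes\bk)|&\ll H^{-\eta},\label{D1}\\
(TT')^{-m}\sum_{(\bq,\bq',\bk,\bk')\in\cT}|\widehat\mu(\bu\otimes\bk+\bu'\otimes\bk')|&\ll H^{-\eta}\label{D2}
\end{align}
for all blocks $\cB,\cB'$ with $H'\leq H$. Then $\mu(\sA^\by_{n,m}(\psi))=1$.
\end{lemma}
\begin{proof}
(a) For $\bq\in\cB$, the function $\sum_{\bp\in\Z^m}W(T(\bq\bx-\by_\bq-\bp))$ majorizes the indicator of $A_\bq$. Poisson summation gives
$$\mu(A_\bq)\ll T^{-m}+T^{-m}\sum_{0<|\bk|\leq T}|\widehat\mu(\bq\otimes\bk)|.$$
Thus $\sum_\bq\mu(A_\bq)\ll S(\psi)+\sum_HH^{-\eta}\log2H<\infty$, and the Borel--Cantelli lemma applies.

(b) Restrict $\psi$ to an interval $[Q_0,Q_1]$, which can only decrease the sums in \eqref{D1} and \eqref{D2}. The constants below do not depend on $Q_0$ or $Q_1$. With $P_\bq$ as in Lemma \ref{select}, define
$$f_\bq(\bt)=\sum_{\substack{\bp\in\Z^m\\p_1\bmod d\,\in P_\bq}}w\Big(\frac{d\bt-\bp-\by_\bq}{\psi(|\bq|)}\Big),\qquad F(\bx)=\sum_{\bq\in\cQ}f_\bq(\bu\bx).$$
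Each $f_\bq$ is smooth, $\Z^m$-periodic and bounded by $1$, and $f_\bq(\bu\bx)$ vanishes outside $A_\bq$. The Fourier coefficients $c_\bq(\bk)$ of $f_\bq$ satisfy
\begin{equation}\label{coeff}
c_\bq(\bo)=\frac{\#P_\bq}{d}\psi(|\bq|)^m,\qquad|c_\bq(\bk)|\leq\psi(|\bq|)^m\,\big|\widehat w\big(\psi(|\bq|)\bk/d\big)\big|.
\end{equation}
By Lemma \ref{select}(i), $M=\sum_\bq c_\bq(\bo)$ tends to infinity with $Q_1$. Put
\begin{align*}
E_1&=\sum_{\bq}\sum_{\bk\neq\bo}|c_\bq(\bk)\,\widehat\mu(\bu\otimes\bk)|,\\
E_2&=\sum_{\bq\nparallel\bq'}\sum_{\bk,\bk'\neq\bo}|c_\bq(\bk)c_{\bq'}(\bk')\,\widehat\mu(\bu\otimes\bk+\bu'\otimes\bk')|.
\end{align*}

If $|\bq|<2H$, then $d\leq(2H)^\varepsilon$. By \eqref{coeff} and the rapid decay of $\widehat w$, we have $\sum_\bk|c_\bq(\bk)|\lesssim1$, and the terms with $|\bk|>H^{2\varepsilon}/\psi(|\bq|)$ contribute $O_N(H^{-N})$ for every $N$. There are $O(H^{2n})$ pairs of vectors of norm less than $2H$. So the terms of $E_1$ and $E_2$ outside the ranges in \eqref{D1} and \eqref{D2} contribute $O(1)$. There are $O((\log2H)^3)$ pairs of blocks with a given $H$ and $H'\leq H$, so the hypotheses give $E_1,E_2\ll1$.

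Expanding in Fourier series, we have $|\int F\,d\mu-M|\leq E_1$. By Lemma \ref{select}(ii), the parallel pairs, including $\bq=\bq'$, contribute at most $C_0F(\bx)$ to $F(\bx)^2$. The non-parallel pairs contribute at most $M^2+2ME_1+E_2$ to $\int F^2\,d\mu$. Hence
$$\int(F-M)^2\,d\mu\leq C_0(M+E_1)+4ME_1+E_2\ll M+1.$$
It follows that $\mu(F=0)\ll(M+1)/M^2$. Letting $Q_1\to\infty$, we find that $\bigcup_{|\bq|\geq Q_0}A_\bq$ has full measure for every $Q_0$.
\end{proof}

We also need the standard relation between dimension and $\ell^2$ averages.

\begin{lemma}\label{energy}
Let $\nu$ be a compactly supported probability measure on $\R^D$, and let $0<\gamma<D$. If every ball of radius $\rho$ has $\nu$-measure $O(\rho^{D-\gamma})$, then
\begin{equation}\label{l2}
\sum_{\xi\in\Z^D,\,|\xi|\leq R}|\widehat\nu(\xi)|^2\ll R^\gamma\qquad(R\geq1).
\end{equation}
If \eqref{l2} holds, then every Borel set of positive $\nu$-measure has Hausdorff dimension at least $D-\gamma$.
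\end{lemma}
\begin{proof}
Let $P(R)=(\nu\times\nu)\{(x,x'):\|x-x'\|\leq1/R\}$. Poisson summation, applied to $\sum_\xi W(\xi/R)|\widehat\nu(\xi)|^2$, shows that the sum in \eqref{l2} is $O(R^DP(R))$. This proves the first claim. Applied to $\sum_{p\in\Z^D}W(R(x-x'-p))$, it shows that \eqref{l2} implies $P(R)\ll R^{\gamma-D}$. Then $\nu$ has finite $s$-energy for every $s<D-\gamma$, which gives the second claim \cite[Chapter 8]{Mat}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
\subsection{Frequencies near a subspace}
For $\bq=(\bb,\br)\in\Z^l\times\Z^{n-l}$, put $\bq^*=\bb+\br\bal\in\R^l$. On $L_{\bal,\bbe}$ we have $\bq\bx=\bq^*\bz+\br\bbe$. In this section we take
$$\cC=\{\bq\in\Z^n:q_n=|\bq|>0,\ |q_1^*|\geq|\bq|/2\}.$$
Once $q_2,\dots,q_n$ are fixed with $q_n=h$, the last condition excludes at most $h$ of the $2h+1$ values of $q_1$. Hence $\cC$ is admissible. Since $h_0$ is large, every $\bq\in\cQ$ satisfies
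\begin{equation}\label{transverse}
|u_1^*|\geq|\bq|^{1-\varepsilon}/2\geq1.
\end{equation}

\begin{lemma}\label{products}
Let $\theta,\theta'\in\R$ and $K,B,K',B'\geq1$. Consider the integer pairs $(k,b)$ with $0<|k|\leq K$, $|b|\leq B$ and $|b+\theta|\geq1$, and the pairs $(k',b')$ satisfying the corresponding primed conditions. Uniformly in $\theta$ and $\theta'$, the number of solutions of
$$|k(b+\theta)+k'(b'+\theta')|<1$$
is $O_\varepsilon\big((KBK'B')^{1/2+\varepsilon}\big)$.
\end{lemma}
\begin{proof}
Sort the numbers $k(b+\theta)$ and $-k'(b'+\theta')$ into unit intervals. By the Cauchy--Schwarz inequality and symmetry, it is enough to show that
$$|k_1(b_1+\theta)-k_2(b_2+\theta)|=|(k_1-k_2)(b_1+\theta)+k_2(b_1-b_2)|<1$$
has $O((KB)^{1+2\varepsilon})$ solutions in unprimed pairs. If $b_1=b_2$, then $k_1=k_2$, which gives $O(KB)$ solutions. Otherwise fix $k_1-k_2$ and $b_1$, in $O(KB)$ ways. The nonzero integer $k_2(b_1-b_2)=O(KB)$ then takes at most two values, and the divisor bound applies.
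\end{proof}

\begin{lemma}\label{strip}
The number of quadruples in $\cT$ satisfying
\begin{equation}\label{near}
|\bu^*\otimes\bk+\bu'^*\otimes\bk'|<1
\end{equation}
is $\lesssim T^mT'^{2m}H^{-l}$.
\end{lemma}
\begin{proof}
We have $|\bu'^*|\ll H'$. The first row of \eqref{near}, together with \eqref{transverse}, gives $|\bk|\leq K$ for some $K\asymp H^{3\varepsilon}T'H'/H$. We may assume that $K\geq1$, since otherwise there is nothing to count. We may also fix an index $j$ with $k_j\neq0$. Then $k'_j\neq0$, again by \eqref{transverse} and \eqref{near}. We now choose the quadruple in four stages.

First choose $d$, $d'$ and the last $n-l$ coordinates of $\bq$ and $\bq'$. Since $q_n\in\cH$, \eqref{block} allows $O(H^{n-l-1}\#\cH)=O(T^mH^{-l})$ choices for these coordinates of $\bq$, and similarly for $\bq'$. So this stage has $\lesssim T^mH^{-l}\,T'^mH'^{-l}$ choices. It fixes real numbers $\theta_i,\theta'_i$ with
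$$u_i^*=u_i+\theta_i,\qquad u_i'^*=u'_i+\theta'_i\qquad(1\leq i\leq l).$$

Next choose $(k_j,u_1,k'_j,u'_1)$. By Lemma \ref{products}, applied to the entry $(1,j)$ of \eqref{near}, there are $\lesssim(KH\cdot T'H')^{1/2}\lesssim T'H'$ choices.

Then, for each $i\neq j$, choose $k_i$ in $O(K)$ ways. Since $|u_1'^*|\geq1$, the entry $(1,i)$ of \eqref{near} leaves $O(1)$ values of $k'_i$. This stage has $O(K^{m-1})\lesssim T'^{m-1}$ choices.

Finally, for $2\leq i\leq l$, choose $u'_i$ in $O(H')$ ways. Since $|k_j|\geq1$, the entry $(i,j)$ leaves $O(1)$ values of $u_i$. This stage has $O(H'^{l-1})$ choices. The product of the four bounds is $\lesssim T^mT'^{2m}H^{-l}$.
\end{proof}

\subsection{The exceptional set}
\begin{proof}[Proof of Theorem \ref{thm1}]
Put $D=m(n-l)$. The set $\sE=\sE_{\bal}(\psi,\by)$ is Borel, because the measure of a section of a Borel set is a Borel function of the parameter. Suppose that $\dim_{\rm H}\sE>D-\gamma_1$. By Frostman's lemma \cite[Theorem 8.8]{Mat}, there are $\gamma\in(0,\gamma_1)$ and a probability measure $\nu$, supported on a compact subset of $\sE$, that gives measure $O(\rho^{D-\gamma})$ to every ball of radius $\rho$.

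Let $\mu$ be the image of the probability measure $W(\bz)\,d\bz\,d\nu(\bbe)/\widehat W(\bo)$ under the map that sends $(\bz,\bbe)$ to the point of $L_{\bal,\bbe}$ with parameter $\bz$. We show that $\mu$ satisfies the dichotomy for every approximating function. Since $W>0$ almost everywhere, Fubini's theorem then gives $\nu(\sE)=0$, which is a contradiction. We may work with a normalized function, taking $\varepsilon$ small in terms of $n$, $m$ and $\gamma_1-\gamma$.

Split $\Xi\in\Z^{nm}$ into its first $l$ rows $\Xi_1$ and its other rows $\Xi_2$, and put $\Xi^*=\Xi_1+\bal^{\mathsf T}\Xi_2$. Then $(\bq\otimes\bk)^*=\bq^*\otimes\bk$ and
$$\widehat\mu(\Xi)=\widehat W(\Xi^*)\,\widehat\nu(\Xi_2)/\widehat W(\bo).$$
This vanishes unless $|\Xi^*|<1$, and that condition leaves $O(1)$ values of $\Xi_1$ for each $\Xi_2$. By \eqref{TH}, all the frequencies in Lemma \ref{criterion} have norm at most some $R\lesssim H^{1+n/m}$. Since $(1+n/m)\gamma_1=l$, Lemma \ref{energy} gives
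\begin{equation}\label{mul2}
\sum_{|\Xi|\leq R}|\widehat\mu(\Xi)|^2\lesssim H^{(1+n/m)\gamma}\leq H^{l-(\gamma_1-\gamma)}.
\end{equation}

\textit{Convergence part:} Only vectors with $|\bq^*|<1$ contribute to \eqref{C}. If $\bq=(\bb,\br)$ is such a vector and $|\bq|=h$, then $|(-\br\bal,\br)|$ differs from $h$ by less than $1$. This expression is a norm in $\br$, so a volume comparison gives $O(h^{n-l-1})$ choices of $\br$. Each allows $O(1)$ choices of $\bb$. By \eqref{block}, the sum in \eqref{C} has $O(T^{2m}H^{-l})$ nonzero terms, and by \eqref{factor} each frequency occurs $\lesssim1$ times. The Cauchy--Schwarz inequality and \eqref{mul2} show that the left side of \eqref{C} is
$$\lesssim T^{-m}\big(T^{2m}H^{-l}\big)^{1/2}\big(H^{l-(\gamma_1-\gamma)}\big)^{1/2}=H^{-(\gamma_1-\gamma)/2}.$$

\textit{Divergence part:} The left side of \eqref{D1} is zero by \eqref{transverse}. Let $r(\Xi)$ be the number of quadruples in $\cT$ with frequency $\Xi$. Lemmas \ref{reps} and \ref{strip} give
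$$\sum_{|\Xi^*|<1}r(\Xi)^2\leq\max_\Xi r(\Xi)\sum_{|\Xi^*|<1}r(\Xi)\lesssim(TT')^{2m}H^{-l}.$$
By the Cauchy--Schwarz inequality and \eqref{mul2}, the left side of \eqref{D2} is
$$(TT')^{-m}\sum_{|\Xi^*|<1}r(\Xi)\,|\widehat\mu(\Xi)|\lesssim H^{-(\gamma_1-\gamma)/2}.$$

For small $\varepsilon$, both parts of Lemma \ref{criterion} apply with $\eta=(\gamma_1-\gamma)/4$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
By hypothesis, there is $\gamma\in(0,\gamma_2)$ such that
\begin{equation}\label{l1}
\sum_{|\Xi|\leq R}|\widehat\mu(\Xi)|\ll R^\gamma\qquad(R\geq1).
\end{equation}
Let $\psi$ be normalized, and take $\cC=\{\bq\in\Z^n:q_n=|\bq|>0\}$. We show that the left sides of \eqref{C}, \eqref{D1} and \eqref{D2} are all $\lesssim H^{\gamma-\gamma_2}$. For small $\varepsilon$, the theorem then follows from Lemma \ref{criterion} with $\eta=(\gamma_2-\gamma)/2$.

\subsection{The first moment}
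In \eqref{C} and \eqref{D1}, every frequency has norm $\lesssim TH$. It occurs $\lesssim1$ times, by \eqref{factor} and, in \eqref{D1}, the bound $d\leq(2H)^\varepsilon$. By \eqref{l1} and \eqref{TH}, both left sides are
$$\lesssim T^{-m}(TH)^\gamma\leq(TH)^{\gamma-\gamma_2}\leq H^{\gamma-\gamma_2}.$$

\subsection{The second moment}
Split $\cT$ into $O(\log2H)$ parts according to the largest $K\in\{1,2,4,\dots,T\}$ with $K\leq|\bk|$. On each part we have $K\leq|\bk|\lesssim K$. Put
$$R=\max\{KH,T'H'\},\qquad\rho=\min\{T^m,\ T'^m(1+T'/K)\}.$$
The frequencies in this part have norm $\lesssim R$, and by Lemma \ref{reps} each occurs $\lesssim\rho$ times. By \eqref{l1}, the part contributes $\lesssim(TT')^{-m}\rho R^\gamma$ to the left side of \eqref{D2}. Since $R\geq H$, it remains to prove that
\begin{equation}\label{goal}
\rho R^{\gamma_2}\leq2(TT')^m.
\end{equation}

If $R=T'H'$, then $\rho\leq T^m$ and $R^{\gamma_2}\leq T'^m$ by \eqref{TH}. If $R=KH$ and $K\geq T'$, then $\rho\leq2T'^m$ and $R^{\gamma_2}\leq(TH)^{\gamma_2}\leq T^m$. In the remaining case, $R=KH$ and $K<T'$. Put $\sigma=m/(m+1)$, and note that $\sigma\leq\gamma_2$ because $n\geq2$. Bounding the minimum by a weighted geometric mean gives
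$$\rho\leq(T^m)^{1-\sigma}(2T'^{m+1}/K)^\sigma\leq2T'^m(T/K)^\sigma.$$
On the other hand, $K\leq T$ gives
$$R^{\gamma_2}=(K/T)^{\gamma_2}(TH)^{\gamma_2}\leq(K/T)^\sigma T^m.$$
So \eqref{goal} holds in all cases, and Theorem \ref{thm2} is proved. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec5}
\subsection{Construction of measures}
We identify $\R^D/\Z^D$ with $[0,1)^D$. For $\kappa\in\{1,2\}$ and a function or measure $G$ on this torus, put
$$\|G\|_{\kappa,\gamma}=\Big(\sum_{\xi\in\Z^D}|\widehat G(\xi)|^\kappa(1+|\xi|)^{-\gamma}\Big)^{1/\kappa}.$$
This norm decreases as $\gamma$ increases. The next lemma follows the idea of \cite{Kau}.

\begin{lemma}\label{product}
Let $\gamma_0>0$. Let $G_H\geq0$ be smooth functions on $\R^D/\Z^D$ such that $\|G_H-1\|_{\kappa,\gamma}\to0$ as $H\to\infty$, for every $\gamma>\gamma_0$. Then there are a sequence $(H_j)$, with $H_1$ as large as we please and $H_{j+1}\geq H_j^2$, and a probability measure $\nu$ supported in $\bigcap_j\supp G_{H_j}$, such that $\|\nu\|_{\kappa,\gamma}<\infty$ for every $\gamma>\gamma_0$.
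\end{lemma}
\begin{proof}
Multiplication by a fixed smooth function is bounded for $\|\cdot\|_{\kappa,\gamma}$. This follows from the triangle inequality and $1+|\xi|\leq(1+|\xi+\zeta|)(1+|\zeta|)$. We can therefore choose $H_j$ inductively so that $\Phi_0=1$ and $\Phi_j=\Phi_{j-1}G_{H_j}$ satisfy
$$\|\Phi_j-\Phi_{j-1}\|_{\kappa,\gamma_0+1/j}\leq2^{-j-1}.$$
Then $\frac12\leq\int\Phi_j\leq\frac32$, and $(\Phi_j)$ is a Cauchy sequence for $\|\cdot\|_{\kappa,\gamma}$ whenever $\gamma>\gamma_0$. Hence the measures $\Phi_j\,dx$ converge weakly to a nonzero measure. Its normalization has the required properties.
\end{proof}

Let $Y,T\geq1$, and let $\cR\subset\Z^N$ be a nonempty set of vectors with $Y/2\leq|\br|\leq Y$. For $N\times m$ matrices $\bbe$, define
\begin{equation}\label{G}
G(\bbe)=\frac{T^m}{\#\cR}\sum_{\br\in\cR}\sum_{\bp\in\Z^m}w(T(\br\bbe-\bp)).
\end{equation}
Every $\bbe\in\supp G$ satisfies $\|\br\bbe\|<1/T$ for some $\br\in\cR$. We have $\widehat G(\Xi)=(\#\cR)^{-1}\sum_{\br\otimes\bk=\Xi}\widehat w(\bk/T)$, and in particular $\widehat G(\bo)=1$. For $0<\delta<\gamma<m$, it follows from \eqref{factor} that
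\begin{equation}\label{Gnorm}
\begin{aligned}
\|G-1\|_{\kappa,\gamma}^\kappa&\ll_{\delta}(\#\cR)^{-\kappa}\sum_{\br\in\cR}\sum_{\bk\neq\bo}|\widehat w(\bk/T)|^\kappa(|\br||\bk|)^{\delta-\gamma}\\
&\ll_{\delta,\gamma}(\#\cR)^{1-\kappa}\,T^m(YT)^{\delta-\gamma}.
\end{aligned}
\end{equation}
Both $\gamma_1$ and $\gamma_2$ are less than $m$, so this range of $\gamma$ suffices for Lemma \ref{product}.

\subsection{The examples}
\begin{proof}[Proof of Theorem \ref{thm3}(a)]
Define $G_H$ by \eqref{G} with
$$N=n-l,\quad Y=H/\log H,\quad T=H^{n/m}\log H,\quad\cR=\{\br\in\Z^{n-l}:Y/2\leq|\br|\leq Y\}.$$
Then $T^m/\#\cR\ll H^l(\log H)^{n+m}$ and $(YT)^{\gamma_1}=H^l$. By \eqref{Gnorm}, Lemma \ref{product} applies with $\kappa=2$ and $\gamma_0=\gamma_1$. Let $\nu$ be the resulting measure, and let $H_j,Y_j,T_j$ be the parameters. Note that $\sum_j1/\log H_j<\infty$. By Lemma \ref{energy}, every Borel set of positive $\nu$-measure has dimension at least $m(n-l)-\gamma_1$. In view of Theorem \ref{thm1}, it is enough to make $\nu$-almost every $\bbe$ exceptional. For each $\bbe\in\supp\nu$ and each $j$, there is $\br_j\in\Z^{n-l}$ with
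$$Y_j/2\leq|\br_j|\leq Y_j,\qquad\|\br_j\bbe\|<1/T_j.$$

For the convergent example, let $\psi=1/T_j$ on $[Y_j/2,Y_j]$ and $\psi=0$ elsewhere. Then $S(\psi)\leq\sum_jY_j^nT_j^{-m}<\infty$. The vectors $\bq=(\bo,\br_j)$ show that $L_{\bo,\bbe}\subset\sA^{\bo}_{n,m}(\psi)$ for every $\bbe\in\supp\nu$.

For the divergent example, let $\psi=\psi_j:=H_j^{-n/m}$ on $(H_j/2,H_j]$ and $\psi=0$ elsewhere. Then $S(\psi)=\infty$. Fix $\bbe\in\supp\nu$ and $\by\in\R^m$, and let
$$U_j=\{\bt\in\R^m/\Z^m:\|\bt+\br\bbe-\by\|<\psi_j\text{ for some }\br\in\Z^{n-l}\text{ with }|\br|\leq H_j\}.$$
Replacing $\br$ by $\br'=\br+i\br_j$ with $0\leq i\leq\log H_j$, we see that every $\bt\in U_j$ satisfies $\|\bt+\br'\bbe-\by\|<2\psi_j$ for at least $\log H_j$ vectors with $|\br'|\leq2H_j$. Hence $U_j$ has measure $O(H_j^{-l}/\log H_j)$. For $\bb\in\Z^l\setminus\{\bo\}$, the map $\bz\mapsto\bb\bz$ modulo $1$ preserves Lebesgue measure. So the set of $\bz\in[0,1)^{lm}$ with $\bb\bz\in U_j$ for some $0<|\bb|\leq H_j$ has measure $O(1/\log H_j)$. By the Borel--Cantelli lemma, almost every point of $L_{\bo,\bbe}$ has only finitely many solutions $\bq=(\bb,\br)$ with $\bb\neq\bo$.

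A solution with $\bb=\bo$ at level $j$ requires $\|\br\bbe-\by\|<\psi_j$ for some $|\br|\leq H_j$. For fixed $\bbe$, this restricts $\by$ modulo $1$ to a set of measure $O(H_j^{-l})$. By the Borel--Cantelli lemma and Fubini's theorem, for almost every $\by$ there are only finitely many such solutions for $\nu$-almost every $\bbe$. For these $\by$ we conclude that $\nu(\sE_{\bo}(\psi,\by))=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(b)]
Define $G_H$ by \eqref{G} with
$$N=n,\qquad Y=H,\qquad T=H^{(n-1)/m}\log H,\qquad\cR=\{(H,0,\dots,0)\}.$$
Then $T^m=H^{n-1}(\log H)^m$ and $(YT)^{\gamma_2}\geq H^{n-1}$. By \eqref{Gnorm}, Lemma \ref{product} applies with $\kappa=1$ and $\gamma_0=\gamma_2$. It gives a probability measure $\mu$ with $\dim_{\ell^1}\mu\geq nm-\gamma_2$. Let $\psi(H_j)=1/T_j$ and $\psi=0$ elsewhere. Then $S(\psi)=\sum_j(\log H_j)^{-m}<\infty$, while $\supp\mu\subset\sA^{\bo}_{n,m}(\psi)$. Theorem \ref{thm2} now forces $\dim_{\ell^1}\mu=nm-\gamma_2$.
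\end{proof}

By \eqref{Gnorm}, the functions $G_H$ used for part (a) also satisfy Lemma \ref{product} with $\kappa=1$ and $\gamma_0=mn/(m+n)$. The product of Lebesgue measure on $[0,1)^{lm}$ with the resulting measure has Fourier $\ell^1$ dimension at least $nm-mn/(m+n)$. The argument for the divergent example shows that the divergence part fails for this product. For $(n,m)=(2,1)$, this gives the lower bound $4/3$ stated in the introduction.

\end{document}
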